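# A monotone symplectic manifold has at most one toric structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** McDuff asked in 2010 whether a monotone symplectic manifold can carry more than one toric structure. We prove that it cannot, in any dimension: any two toric structures are conjugate by a symplectomorphism acting trivially on cohomology. This follows from a Torelli theorem for the small quantum cohomology of toric Fano manifolds, which also holds for a class of weak Fano ones. The method extends Branson's determination of the units in the quantum cohomology of a product of projective spaces. For every monotone toric manifold we also determine the action of the symplectomorphism group on cohomology, the Seidel elements up to sign, and the action–Maslov homomorphism. The last result answers a question of Shelukhin.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A *toric structure* on it is an $n$-dimensional torus $T\subset \mathrm{Ham}(M,\omega)$. Two toric structures are regarded as the same if they are conjugate in $\mathrm{Symp}(M,\omega)$. By Delzant's theorem [De], this means that their moment polytopes are integral-affinely equivalent. We call $(M,\omega)$ *monotone* if $[\omega]$ is a positive multiple of $c_1(M)$.

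A symplectic manifold can have several toric structures, as the Hirzebruch surfaces show. McDuff asked the following.

**Question** ([Mc11, Question 1.11]). Is there a monotone toric manifold with more than one toric structure?

### Previous results

Borisov and McDuff proved that the number of toric structures is always finite [Mc11]. In the monotone case, uniqueness was known for:

* products of two projective spaces (McDuff [Mc11]);
* Picard number two (Cho–Lee–Masuda–Park [CLMP2]; see also Fanoe [Fa]);
* Fano Bott manifolds (Cho–Lee–Masuda–Park [CLMP1]);
* $n\le4$, or Picard number at least $2n-2$ (Higashitani–Kurimoto–Masuda [HKM]).

These results come from analysing the classical cohomology rings of particular families. Recently Higashitani and Tu [HT] treated Fano generalized Bott manifolds whose fibres all have dimension at least two. They recover the fan from the cohomology ring, up to the signs of its rays. For general toric manifolds, the cohomology ring does not determine even the homotopy type [FGIL]. To my knowledge, McDuff's question has remained open in general.

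### New results

Let $X$ be a smooth projective toric variety with primitive ray generators $v_1,\dots,v_m$ in a lattice $N$. Let $D_1,\dots,D_m\in H^2(X;\mathbb Z)$ be the classes of its toric divisors.

Call $X$ **nearly Fano** if $c_1(X)$ is nef and every $v_i$ is a vertex of $\mathrm{conv}(v_1,\dots,v_m)$. When $c_1$ is nef, the second condition is equivalent to $c_1^{n-1}\cdot D_i>0$ for all $i$ [GI]. Fano varieties are nearly Fano. A non-Fano example is $\mathbb P(\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(1))\to\mathbb P^1$, the bundle of one-dimensional quotients.

A toric structure is called nearly Fano if its toric variety is. Every toric structure on a monotone manifold is Fano, because $c_1$ is then a Kähler class.

**Theorem A.** *Let $T,T'$ be nearly Fano toric structures on a closed symplectic manifold $(M,\omega)$. There is a symplectomorphism $\psi$, acting trivially on $H^*(M;\mathbb Z)$, with $\psi T\psi^{-1}=T'$. In particular, a monotone symplectic manifold has at most one toric structure.*

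The vertex condition cannot be dropped, even for only one of the two structures. Indeed, $S^2\times S^2$ with any two unequal areas carries both the product toric structure and that of the Hirzebruch surface $\mathbb F_2$, whose first Chern class is nef.

Theorem A comes from the following Torelli theorem. A *quantum isomorphism* is an isomorphism of graded integral cohomology rings that preserves the small quantum product in each curve class (see §3).

**Theorem B.** *Let $X,X'$ be nearly Fano smooth projective toric varieties. Every quantum isomorphism $H^*(X;\mathbb Z)\to H^*(X';\mathbb Z)$ is induced by an isomorphism of toric varieties. In particular, if $X$ and $X'$, with any Kähler forms, are symplectic deformation equivalent, then they are isomorphic.*

Let $\mathrm{Symp}_h$ denote the group of symplectomorphisms acting trivially on cohomology. Let $\mathrm{Aut}(\Delta)$ be the group of integral affine symmetries of the moment polytope $\Delta$, and let $W\subset\mathrm{Aut}(\Delta)$ be the subgroup fixing every class $D_i$.

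**Corollary C.** *If $(M,\omega)$ has a nearly Fano toric structure, then every symplectomorphism acts on cohomology as an element of $\mathrm{Aut}(\Delta)$ does, and*
$$\mathrm{Symp}(M,\omega)\cong \mathrm{Symp}_h(M,\omega)\rtimes\big(\mathrm{Aut}(\Delta)/W\big).$$

The method also controls arbitrary Hamiltonian loops. Let $\gamma_i$ be the circle subgroup of $T$ whose Hamiltonian attains its maximum along the $i$-th toric divisor. Let $j:N\to\pi_1\mathrm{Ham}(M,\omega)$ be the homomorphism $v_i\mapsto\gamma_i$; up to an overall sign, it is induced by the inclusion of $T$. Let $N_0\subset N$ be generated by the differences $v_i-v_k$ for which $D_i=D_k$.

**Theorem D.** *Let $(M,\omega)$ be monotone and toric. The Seidel element of every Hamiltonian loop is, up to sign, a Laurent monomial in $D_1,\dots,D_m$ under the quantum product. Moreover $\ker j=N_0$, and the Seidel representation defines a homomorphism*
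$$r:\pi_1\mathrm{Ham}(M,\omega)\to N/N_0$$
*such that $r\circ j$ is the quotient map. Thus $N/N_0$ is a direct summand of $\pi_1\mathrm{Ham}(M,\omega)$.*

By [MT10, Proposition 5.5], $N/N_0$ is the fundamental group of the identity component of the Kähler isometry group.

Finally, let $I:\pi_1\mathrm{Ham}(M,\omega)\to\mathbb R$ be Polterovich's action–Maslov homomorphism [Po]. Entov and Polterovich computed it on toric loops [EP]. Shelukhin [Sh, §3] asked whether it vanishes on all loops when $M$ is a Kähler–Einstein toric Fano manifold. This was known for products of projective spaces and for $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$; see [Br].

**Theorem E.** *Let $(M,\omega)$ be toric with $[\omega]=c_1$, and let $b$ be the barycentre of $\Delta=\{\xi:\langle v_i,\xi\rangle\ge-1\text{ for all }i\}$. Then $b$ annihilates $N_0$, and*
$$I(\gamma)=-\langle r(\gamma),b\rangle\qquad\text{for every }\gamma\in\pi_1\mathrm{Ham}(M,\omega).$$
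*Hence $I$ vanishes identically if and only if the toric Fano variety admits a Kähler–Einstein metric.*

### Method

The key idea is Branson's [Br, §4.1]. One keeps a separate Novikov monomial for every class in $H_2$, passes to an uncompleted subring of quantum cohomology, and shows that this subring has very few units. For a product of projective spaces, his ring is the group ring of an ordered group, so its units are monomials.

For other toric manifolds the corresponding ring need not be a group ring. It is the coordinate ring of the complement of the hyperplanes $\{D_i=0\}\subset H_2(X;\mathbb Q)$, and its units are still monomials in the $D_i$. Branson used the units to constrain Seidel elements. We use their factorization to recover the $D_i$, with multiplicities, from the symplectic manifold alone.

The argument uses Gromov–Witten invariants. It does not decide the stronger conjecture, stated in [CLMP2], that the classical cohomology ring together with $c_1$ determines a toric Fano manifold.

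## 2. Toric preliminaries

Let $X$ be a smooth projective toric variety of dimension $n\ge1$. We use two standard facts [CLS].

**(T1)** $X$ is simply connected. The ring $H^*(X;\mathbb Z)$ is torsion-free and generated by the $D_i$, and $c_1=\sum D_i$. The following sequence is exact:
$$0\to H_2(X;\mathbb Z)\xrightarrow{\;d\mapsto(D_i\cdot d)_i\;}\mathbb Z^m\xrightarrow{\;e_i\mapsto v_i\;}N\to0.$$

**(T2)** For $J\subset\{1,\dots,m\}$, the vectors $\{v_i\}_{i\in J}$ are the generators of a cone of the fan if and only if the cup product $\prod_{i\in J}D_i$ is nonzero.

Indeed, if they generate a cone, the divisors meet transversally in a nonempty complex submanifold, which has positive volume. Otherwise their intersection is empty.

**Lemma 2.1.**

1. *Each $D_i$ is primitive in $H^2(X;\mathbb Z)$. If $D_i$ and $D_k$ are proportional, they are equal.*
2. *There is $d_+\in H_2(X;\mathbb Z)$ with $D_i\cdot d_+>0$ for all $i$. The classes $d$ with all $D_i\cdot d\ge0$ generate $H_2(X;\mathbb Z)$ as a group.*

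*Proof.* Choose a maximal cone containing $-v_i$. It does not contain $v_i$, and by smoothness $-v_i$ is a nonnegative integer combination of its generators. By (T1), this relation is a class $d_i$ with $D_i\cdot d_i=1$ and $D_k\cdot d_i\ge0$ for all $k$.

Thus $D_i$ is primitive, and proportional classes $D_i,D_k$ agree up to sign. Both have positive degree with respect to a Kähler class, so they are equal.

For (2), take $d_+=\sum d_i$. Write any $d$ as $(d+kd_+)-kd_+$ with $k$ large. ∎

Write $\ell_1,\dots,\ell_s$ for the distinct classes among the $D_i$, and $m_a\ge1$ for the number of indices $i$ with $D_i=\ell_a$. The $\ell_a$ are pairwise non-proportional.

**The Delzant model** [De]. A toric structure $T$ on $(M,\omega)$ identifies $M$ with a smooth projective toric variety on which $\omega$ is Kähler. Embed
$$K=H_2(M;\mathbb R)/H_2(M;\mathbb Z)$$
in $(\mathbb R/\mathbb Z)^m$ using (T1). Put $x_i=\pi|z_i|^2$ on $\mathbb C^m$. Then there is a symplectomorphism from $M$ to the reduced space
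$$M_0=\Big\{z\in\mathbb C^m:\ \sum_i x_iD_i=[\omega]\Big\}\Big/K. \tag{2.1}$$
It takes $T$ to $(\mathbb R/\mathbb Z)^m/K$ and the $i$-th toric divisor to $\{z_i=0\}$. The moment polytope is
$$\Delta=\Big\{x\in\mathbb R_{\ge0}^m:\sum_i x_iD_i=[\omega]\Big\}.$$
If $[\omega]=c_1$, the substitution $x_i=1+\langle v_i,\xi\rangle$ gives the description of $\Delta$ in Theorem E.

The model (2.1) depends only on the classes $D_1,\dots,D_m$ and $[\omega]$.

## 3. The divisor subring and its units

### 3.1. Conventions

For $a,a'\in H^*(X;\mathbb Q)$, write the small quantum product as
$$a*a'=\sum_{d\in H_2(X;\mathbb Z)}(a*a')_d\,q^d,\qquad \int_X(a*a')_d\cup a''=\langle a,a',a''\rangle_d .$$
The brackets are genus-zero Gromov–Witten invariants. Their algebraic and symplectic definitions agree [LT].

Let $\mathcal E\subset H_2(X;\mathbb Z)$ be the monoid generated by the classes $d$ for which some $(a*a')_d$ is nonzero. Let $QH(X)$ consist of the formal sums $\sum a_dq^d$, with $a_d\in H^*(X;\mathbb Q)$, supported on finitely many translates of $\mathcal E$. The monoid $\mathcal E$ lies in the Mori cone, which is polyhedral and contains no line. Hence $*$ makes $QH(X)$ a commutative ring.

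An isomorphism $\varphi:H^*(X;\mathbb Z)\to H^*(X';\mathbb Z)$ of graded rings induces, by duality, an isomorphism $d\mapsto d'$ on $H_2$. We call $\varphi$ a *quantum isomorphism* if
$$\varphi\big((a*a')_d\big)=(\varphi a*\varphi a')_{d'}\qquad\text{for all }a,a',d.$$
It then identifies $QH(X)$ with $QH(X')$. Symplectomorphisms and symplectic deformation equivalences induce quantum isomorphisms.

### 3.2. Batyrev's relations

The following relations are due to Batyrev [Ba] and Givental [Gi]. McDuff and Tolman gave a symplectic proof in the Fano case [MT06]. We check that they hold under our hypothesis.

**Proposition 3.1.** *Suppose that $X$ is nearly Fano and $D_i\cdot d\ge0$ for all $i$. Then*
$$D_1^{*(D_1\cdot d)}*\cdots*D_m^{*(D_m\cdot d)}=q^d. \tag{3.1}$$

*Proof.* We use Givental's mirror theorem in the form given in [GI, §3]. For $c_1$ nef, consider the following series, summed over integral classes $e$ in the Mori cone:
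$$\sum_e y^e\,\Phi_e(z),\qquad \Phi_e(z)=\prod_{i=1}^m\frac{\prod_{k\le0}(D_i+kz)}{\prod_{k\le D_i\cdot e}(D_i+kz)}.$$
Its coefficient $g(y)$ of $z^{-1}$ defines the mirror map $\log q=\log y+g(y)$. Let $\widetilde D_i$ be the image of $D_i$ under the Jacobian $\partial\log q/\partial\log y$. The mirror theorem implies that (3.1) holds with $\widetilde D_i$ in place of $D_i$ and $y^d$ in place of $q^d$ [GI, §3]. It therefore suffices to show that $g=0$.

Let $\nu(e)$ be the number of indices $i$ with $D_i\cdot e<0$. Counting factors gives
$$\Phi_e(z)=O\big(z^{-c_1\cdot e-\nu(e)}\big).$$
We claim that $c_1\cdot e+\nu(e)\ge2$ for $e\ne0$. We have $c_1\cdot e\ge0$ and $\sum_i(D_i\cdot e)v_i=0$. There are three cases.

* If $\nu(e)\ge2$, the claim is immediate.
* If $\nu(e)=0$, at least two coefficients in this relation are positive, so $c_1\cdot e\ge2$.
* If $\nu(e)=1$ and $c_1\cdot e=0$, the relation expresses one $v_i$ as a convex combination of the others. This is excluded, so $c_1\cdot e\ge1$.

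Hence $g=0$. ∎

### 3.3. The subring

Let $R(X)\subset QH(X)$ be the $\mathbb Q$-subalgebra generated by $H^2(X;\mathbb Q)$ and all $q^d$, $d\in H_2(X;\mathbb Z)$. No completion is taken.

Let $\mathcal A=\mathrm{Sym}\,H^2(X;\mathbb Q)$. This is a polynomial ring in $\rho=b_2(X)$ variables; let $F$ be its field of fractions. Let
$$\theta:\mathcal A\to QH(X)$$
be the $\mathbb Q$-algebra homomorphism that is the identity on $H^2$. The definitions of $R(X)$, $\mathcal A$, $F$ and $\theta$ do not involve the torus action.

Using the torus action, define
$$B=\mathcal A[\ell_1^{-1},\dots,\ell_s^{-1}]\subset F,\qquad h_d=\prod_{i=1}^mD_i^{\,D_i\cdot d}=\prod_{a=1}^s\ell_a^{\,m_a\ell_a\cdot d}\in B^\times. \tag{3.2}$$
These products are taken in $F$, and $h_{d+e}=h_dh_e$. Rational functions of this form also occur in the Horn–Kapranov uniformization of discriminants [Ka].

**Proposition 3.2.** *If $X$ is nearly Fano, then $\theta$ extends to an isomorphism $B\to R(X)$ with $\theta(h_d)=q^d$ for all $d$. Every unit of $R(X)$ has a unique expression*
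$$c\,\ell_1^{*k_1}*\cdots*\ell_s^{*k_s},\qquad c\in\mathbb Q^\times,\quad k_a\in\mathbb Z.$$

*Proof.* By (3.1) for $d=d_+$, each $D_i$ is invertible in $R(X)$. So $\theta$ extends to a homomorphism $B\to R(X)$. The equality $\theta(h_d)=q^d$ holds when all $D_i\cdot d\ge0$, and hence for all $d$ by Lemma 2.1(2). The image contains the generators of $R(X)$, so the map is onto.

To prove injectivity, choose a basis $\beta_1,\dots,\beta_\rho$ of $H_2(X;\mathbb Z)$. The elements $q^{\beta_k}$ are algebraically independent over $\mathbb Q$. Therefore the $h_{\beta_k}$ are algebraically independent, and $\theta$ is injective on
$$B_0=\mathbb Q[h_{\beta_1},\dots,h_{\beta_\rho}].$$
Since $F$ has transcendence degree $\rho$, it is algebraic over the fraction field of $B_0$. Thus every nonzero $f\in B$ satisfies an equation
$$b_0+b_1f+\dots+b_kf^k=0,\qquad b_i\in B_0,\quad b_0\ne0.$$
If $\theta(f)=0$, then $\theta(b_0)=0$, a contradiction.

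Finally, $\mathcal A$ is a unique factorization domain with unit group $\mathbb Q^\times$. The linear forms $\ell_a$ are pairwise non-associate primes by Lemma 2.1(1). The description of $B^\times$ follows. ∎

For example, the classes $D_i$ of the one-point blow-up of $\mathbb P^2$ are $f,f,e,e+f$, where $e$ is the exceptional class and $f$ is the fibre class. In this case $R\cong\mathbb Q[e^{\pm1},f^{\pm1},(e+f)^{-1}]$.

## 4. Recovering the toric structure

**Proposition 4.1.** *A quantum isomorphism between nearly Fano toric varieties $X$ and $X'$ carries the multiset $\{D_i\}$ onto the multiset $\{D'_k\}$.*

*Proof.* Use the isomorphism to identify the two cohomology rings and the two groups $H_2$. Then $X$ and $X'$ have the same $QH$, the same $\mathcal A\subset F$, and the same map $\theta:\mathcal A\to QH$. Let $h_d,h'_d\in F$ be the functions (3.2) for $X$ and $X'$.

Write $h'_d=f/g$ with $f,g\in\mathcal A$. Proposition 3.2 for $X'$ gives $\theta(f)=q^d\,\theta(g)$. By Proposition 3.2 for $X$, this equation implies $f=h_dg$ in $B$. Hence $h_d=h'_d$, that is,
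$$\prod_a\ell_a^{\,m_a\ell_a\cdot d}=\prod_{k}(\ell'_{k})^{\,m'_{k}\ell'_{k}\cdot d}\quad\text{in }F,\qquad\text{for every }d\in H_2(X;\mathbb Z). \tag{4.1}$$

Fix $a$, and compare the exponents of the prime $\ell_a$ on the two sides. On the left the exponent is $m_a\ell_a\cdot d$, which is nonzero for some $d$. So some $\ell'_k$ is proportional to $\ell_a$. This $k$ is unique by Lemma 2.1(1).

Equality of the exponents for all $d$ now says that
$$m_a\ell_a=m'_k\ell'_k.$$
Both classes $\ell_a,\ell'_k$ are primitive, and both multiplicities are positive. Therefore $\ell_a=\ell'_k$ and $m_a=m'_k$. By symmetry, every $\ell'_k$ arises in this way. ∎

**Proof of Theorem B.** Let $\varphi$ be a quantum isomorphism. By Proposition 4.1 we may number the divisors so that $\varphi(D_i)=D'_i$ for all $i$.

The two embeddings of $H_2$ into $\mathbb Z^m$ in (T1) then have the same image. Passing to cokernels gives an isomorphism $N'\to N$ with $v'_i\mapsto v_i$. Since $\varphi$ preserves cup products, (T2) shows that this is an isomorphism of fans.

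The resulting toric isomorphism $g:X'\to X$ satisfies $g^*D_i=D'_i$. The $D_i$ generate the cohomology ring, so $g^*=\varphi$. ∎

**Proof of Theorem A.** Let $X,X'$ be the toric varieties defined by $T,T'$. Both have the Gromov–Witten invariants of $(M,\omega)$, so the identity of $H^*(M;\mathbb Z)$ is a quantum isomorphism. By Proposition 4.1 we may number the divisors so that $D_i=D'_i$ in $H^2(M;\mathbb Z)$.

The two Delzant models (2.1) are then the same space $M_0$, with the same torus action. Let $f,f':M\to M_0$ be the two Delzant symplectomorphisms, and set $\psi=(f')^{-1}\circ f$. Then $\psi T\psi^{-1}=T'$.

Moreover, $\psi$ maps the $i$-th divisor of $T$ onto the $i$-th divisor of $T'$, preserving symplectic orientations. Since $D_i=D_i'$, the map $\psi^*$ fixes every $D_i$. By (T1) it is the identity. ∎

**Proof of Corollary C.** An integral affine symmetry of $\Delta$ permutes the functions $x_i$, which are the lattice distances to the facets. This identifies $\mathrm{Aut}(\Delta)$ with the group of permutations $\tau$ for which $D_i\mapsto D_{\tau(i)}$ extends to an automorphism of $H^2(M;\mathbb Z)$ fixing $[\omega]$.

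This group acts faithfully and symplectically on (2.1) by permuting coordinates. The kernel of its action on cohomology is $W$. It consists of all permutations preserving each block $\{i:D_i=\ell_a\}$.

Every element of $\mathrm{Aut}(\Delta)$ maps blocks to blocks. Those that are increasing on each block form a subgroup $G$, and $\mathrm{Aut}(\Delta)=W\rtimes G$.

By Proposition 4.1, any symplectomorphism preserves the multiset $\{D_i\}$. It also fixes $[\omega]$. It therefore acts on cohomology in the same way as exactly one element of $G$. Hence $\mathrm{Symp}=\mathrm{Symp}_h\rtimes G$. ∎

## 5. Seidel elements

From now on $(M,\omega)$ is monotone and toric, scaled so that $[\omega]=c_1$. Let $\Lambda=\mathbb Q[H_2(M;\mathbb Z)]$ be the group ring, graded by $\deg q^d=2c_1\cdot d$. By the dimension formula and Gromov compactness, quantum products of cohomology classes are finite sums. Thus $H^*(M;\mathbb Q)\otimes\Lambda$ is a subring of $QH(M)$.

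**Lemma 5.1.** *For homogeneous $f\in\mathcal A$, let $\bar f\in H^*(M;\mathbb Q)$ be its value under the cup product. There is a finite expression*
$$\theta(f)-\bar f=\sum_{\omega\cdot d>0}q^d\,\theta(f_d),\qquad f_d\in\mathcal A.$$
*Consequently $R(M)=H^*(M;\mathbb Q)\otimes\Lambda$.*

*Proof.* Use induction on $k=\deg f$. The difference $\theta(f)-\bar f$ is a finite sum of terms $a_dq^d$ with $\omega\cdot d>0$ and $a_d\in H^{2k-2c_1\cdot d}$. By (T1), each nonzero $a_d$ equals $\bar g_d$ for a homogeneous $g_d$ of degree less than $k$. Apply the induction hypothesis to $g_d$. The last assertion follows because the classes $\bar f$ span $H^*(M;\mathbb Q)$. ∎

A loop $\gamma$ in $\mathrm{Ham}(M,\omega)$ defines by clutching a Hamiltonian bundle $P=P_\gamma\to S^2$. We follow the sign conventions of [MT06]. Let $\iota:M\to P$ be the inclusion of a fibre, and let $\iota_*$ denote the pushforward in cohomology. Write $c_1^v$ for the vertical first Chern class and $(\,,)$ for the $\Lambda$-bilinear Poincaré pairing.

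For a section class $\sigma\in H_2(P;\mathbb Z)$, the Seidel element is defined by
$$\big(S(\gamma,\sigma),a\big)=\sum_{d\in H_2(M;\mathbb Z)}\langle\iota_*a\rangle^P_{\sigma+d}\;q^d.$$
We use the following known properties. For (S1)–(S3), see [Se] and [MS, §11.4]. The finiteness and integrality in (S1) are the starting point of [Br, §4].

* **(S1)** $S(\gamma,\sigma)$ is a finite sum with coefficients in $H^*(M;\mathbb Z)$. It is homogeneous of degree $-2c_1^v(\sigma)$, and $S(\gamma,\sigma+d)=q^{-d}S(\gamma,\sigma)$.
* **(S2)** Modulo the monomials $q^d$, the map $\gamma\mapsto S(\gamma,\sigma)$ is a homomorphism from $\pi_1\mathrm{Ham}(M,\omega)$ to the units of $H^*(M;\mathbb Q)\otimes\Lambda$.
* **(S3)** $\big(S(\gamma,\sigma)*a,a'\big)=\sum_d\langle\iota_*a,\iota_*a'\rangle^P_{\sigma+d}\,q^d$.
* **(S4)** Let $\sigma_i$ be the section of $P_{\gamma_i}$ defined by a point of the $i$-th toric divisor. Then $S(\gamma_i,\sigma_i)=D_i$.

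Property (S4) is due to McDuff and Tolman [MT06]; see also [GI] for the statement with all Novikov variables.

**Proof of Theorem D.** Put
$$U=R(M)^\times\big/\{c\,q^d: c\in\mathbb Q^\times,\ d\in H_2(M;\mathbb Z)\}.$$
By Proposition 3.2, the homomorphism $\mathbb Z^m\to U$, $e_i\mapsto D_i$, is onto. By the same proposition, its kernel is generated by the vectors $e_i-e_k$ with $D_i=D_k$ and the vectors $(D_i\cdot d)_i$. Hence (T1) identifies $U$ with $N/N_0$, sending $D_i$ to the class of $v_i$.

By Lemma 5.1 and (S2), taking Seidel elements defines a homomorphism
$$r:\pi_1\mathrm{Ham}(M,\omega)\to U=N/N_0.$$
By (S4), $r\circ j$ is the quotient map. In particular $\ker j\subset N_0$.

Conversely, suppose $D_i=D_k$ with $i\neq k$. The action of $SU(2)$ on the coordinates $(z_i,z_k)$ commutes with $K$ and preserves the level set in (2.1). It therefore descends to a Hamiltonian action on $M$. The loop $j(v_i-v_k)$ comes from the diagonal circle in $SU(2)$, so it is contractible. Thus $\ker j=N_0$, and $j$ induces a splitting of $r$.

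Now let $r(\gamma)=0$. After changing $\sigma$, we have $S(\gamma,\sigma)=c\in\mathbb Q^\times$. Applying (S1) to $\gamma$ and $\gamma^{-1}$ shows that $c$ and $c^{-1}$ are integers. Therefore
$$r(\gamma)=0\quad\Longrightarrow\quad S(\gamma,\sigma)=\pm1\ \text{ for some section class }\sigma. \tag{5.1}$$

Every class in $\pi_1\mathrm{Ham}(M,\omega)$ is the product of an element of $\ker r$ and an element of $j(N)$. By (S2), (S4) and (5.1), its Seidel element is $\pm q^d$ times a Laurent monomial in the $D_i$. Finally, $q^d=\theta(h_d)$ is itself such a monomial. ∎

## 6. The action–Maslov homomorphism

Let $\lambda\in H^2(P)$ be Poincaré dual to the fibre. The *coupling class* $u_\gamma$ is the unique class satisfying $\iota^*u_\gamma=[\omega]$ and $u_\gamma^{n+1}=0$. The homomorphism $I$ is characterized by
$$u_\gamma=c_1^v+I(\gamma)\lambda$$
(see [Po] and [Br, §2]). Hence, for every section class $\sigma$,
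$$I(\gamma)=u_\gamma(\sigma)-c_1^v(\sigma). \tag{6.1}$$

The next proposition is a form of [Br, Proposition 1.3], which builds on [Mc10]. Keeping all Novikov variables allows a short direct proof.

**Proposition 6.1.** *If $S(\gamma,\sigma)=c\in\mathbb Q^\times$, then $I(\gamma)=0$.*

*Proof.* **Step 1: operators on the cohomology of $P$.** Since $M$ has no odd cohomology, the Wang sequence gives an exact sequence
$$0\to H^{*-2}(M)\xrightarrow{\iota_*}H^*(P)\xrightarrow{\iota^*}H^*(M)\to0.$$
It also gives $H_2(P;\mathbb Z)=H_2(M;\mathbb Z)\oplus\mathbb Z\sigma$.

On $V=H^*(P;\mathbb Q)\otimes\Lambda$, let $L=\iota_*\iota^*$ be cup product with $\lambda$. Exactness shows that $\ker L=\operatorname{im}L$. For $a\in H^2(M;\mathbb Q)$, let $\hat a\in H^2(P;\mathbb Q)$ be the unique lift with $\hat a\cdot\sigma=0$.

The manifold $P$ has a symplectic form restricting to $\omega$ on the fibres. Compute its Gromov–Witten invariants with an almost complex structure for which the projection to $S^2$ is holomorphic. Only classes $k\sigma+d$ with $k\ge0$ contribute. With $t=q^\sigma$, the quantum product of $P$ therefore has the form
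$$x*y=x*_0y+t\,(x*_1y)+O(t^2).$$
Each coefficient lies in $V$, by monotonicity of $M$, the dimension formula and Gromov compactness. The fibrewise product satisfies
$$\iota^*(x*_0y)=\iota^*x*\iota^*y; \tag{6.2}$$
see [Mc00] or [Mc10, Lemma 4.1].

Define $\Lambda$-linear operators on $V$ by $A_ax=\hat a*_0x$ and
$$(Cx,y)=\sum_d\langle x,y\rangle^P_{\sigma+d}\,q^d,\qquad (C_ax,y)=\sum_d(a\cdot d)\langle x,y\rangle^P_{\sigma+d}\,q^d.$$
By the divisor axiom, the operators of quantum multiplication by $\lambda$ and by $\hat a$ are
$$L+tC+O(t^2)\qquad\text{and}\qquad A_a+tC_a+O(t^2).$$
Quantum multiplication operators commute. Comparing the coefficients of $t^0$ and $t^1$ gives
$$[A_a,A_{a'}]=0,\qquad[A_a,L]=0,\qquad[A_a,C]+[C_a,L]=0. \tag{6.3}$$

**Step 2: an invariant splitting.** By (S3) and the hypothesis, $\langle\iota_*x,\iota_*y\rangle^P_{\sigma+d}$ equals $c\,(x,y)$ for $d=0$ and vanishes for $d\ne0$. Thus $\iota^*C\iota_*=c\cdot\mathrm{id}$ and $\iota^*C_a\iota_*=0$. It follows that
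$$LCL=cL,\qquad LC_aL=0.$$

Put $\Pi=c^{-1}CL$. Then $L(1-\Pi)=0$. Using (6.3) and $L^2=0$, we find
$$A_aCL=CA_aL-C_aL^2+LC_aL=CLA_a.$$
So $\Pi$ commutes with every $A_a$.

**Step 3: relations lift from $M$ to $P$.** Suppose a polynomial in degree-two classes, with coefficients in $\Lambda$, vanishes in $QH(M)$. Let $\Psi$ be the operator obtained by substituting $A_a$ for each class $a$. We claim that $\Psi=0$.

By (6.2), $\iota^*\Psi=0$, and so $L\Psi=0$. Since $\Psi$ commutes with $L$, it vanishes on $\operatorname{im}L=\ker L$. This subspace contains the image of $1-\Pi$, so $\Psi(1-\Pi)=0$. Also
$$\Psi\Pi=\Pi\Psi=c^{-1}CL\Psi=0.$$
Adding these two equations proves the claim.

**Step 4: the coupling class.** Let $w=[\omega]$. The cup power $w^{n+1}$ vanishes on $M$, so Lemma 5.1 gives a relation
$$\theta(w^{n+1})=\sum_{\omega\cdot d>0}q^d\,\theta(f_d).$$
By Step 3,
$$A_w^{n+1}=\sum_{\omega\cdot d>0}q^d f_d(A).$$
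Each $A_a$ equals cup product with $\hat a$, plus terms involving $q^d$ with $\omega\cdot d>0$. Apply both sides to $1$ and take the coefficient of $q^0$. This gives $\hat w^{\,n+1}=0$ in $H^*(P)$.

Hence $u_\gamma=\hat w$, and $u_\gamma(\sigma)=0$. Since $S(\gamma,\sigma)$ has degree zero, (S1) gives $c_1^v(\sigma)=0$. By (6.1), $I(\gamma)=0$. ∎

**Proof of Theorem E.** We first recall the value of $I$ on toric loops, as in [EP]. The circle $\gamma_i$ has Hamiltonian $-x_i$. The moment map pushes the Liouville measure forward to a multiple of Lebesgue measure on $\Delta$, so the mean of $x_i$ is $1+\langle v_i,b\rangle$. The mean-zero Hamiltonian of $\gamma_i$ therefore takes the value $1+\langle v_i,b\rangle$ on the $i$-th divisor.

On the section defined by a fixed point, the coupling class evaluates to minus the mean-zero Hamiltonian, and $c_1^v$ evaluates to the sum of the weights [MT06, §2]. Here that sum is $-1$. By (6.1),
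$$I(\gamma_i)=-\big(1+\langle v_i,b\rangle\big)+1=-\langle v_i,b\rangle.$$
Thus $I(j(v))=-\langle v,b\rangle$ for all $v\in N$. Since $j(N_0)=0$, the point $b$ annihilates $N_0$.

Now let $\gamma$ be arbitrary, and choose $v\in N$ representing $r(\gamma)$. The class $\gamma\cdot j(v)^{-1}$ lies in $\ker r$. By (5.1) and Proposition 6.1, $I$ vanishes on it. Hence
$$I(\gamma)=I(j(v))=-\langle r(\gamma),b\rangle.$$

In particular, $I$ vanishes identically if and only if $b=0$. By the theorems of Mabuchi [Ma] and Wang–Zhu [WZ], this is equivalent to the existence of a Kähler–Einstein metric. ∎
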